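\documentclass[10pt,a4paper]{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[lemma]{Remark}
\numberwithin{equation}{section}

\newcommand{\RR}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\cJ}{\mathcal J}
\newcommand{\bJ}{\mathbb J}
\newcommand{\cH}{\mathcal H}
\newcommand{\cE}{\mathcal E}
\newcommand{\fk}{\mathfrak k}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fs}{\mathfrak s}
\newcommand{\om}{\omega}
\newcommand{\Om}{\Omega}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}

\begin{document}

\title[Marginal deformations and the type IIB system]{Marginal deformations of Sasaki--Einstein backgrounds and the type IIB system in dimension $6$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the supersymmetry equations of type IIB supergravity, coupled to the Bianchi identity for the Ramond--Ramond flux, on the cone over a compact Sasaki--Einstein $5$-manifold. We prove that every small polystable holomorphic function of degree three on the cone is the superpotential of a smooth $AdS_5$ solution. For the round sphere, this gives the supergravity duals of the Leigh--Strassler deformations of $N=4$ Yang--Mills theory near the undeformed point. The proof reduces the equations to an elliptic system of mixed order transverse to the Reeb foliation.
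\end{abstract}

\maketitle

\section{Introduction}\label{sec:intro}

Leigh and Strassler \cite{LS} found that $N=4$ Yang--Mills theory lies in a family of $N=1$ conformal field theories, labelled by the cubic superpotentials
\begin{equation}\label{eq:hesse}
f=a_1\,xyz+a_2\,(x^3+y^3+z^3).
\end{equation}
Through the AdS/CFT correspondence, this predicts a family of solutions of type IIB supergravity deforming $AdS_5\times S^5$. The later work \cite{Kol,GKSTW} extends the prediction to any Sasaki--Einstein $5$-manifold in place of $S^5$: a marginal deformation should be realized precisely when it is polystable, in the sense of geometric invariant theory. In this paper we prove the existence of the predicted solutions for all small superpotential deformations.

Explicit solutions were obtained by Lunin and Maldacena \cite{LM} when the deformation preserves a $2$-torus, which in \eqref{eq:hesse} is the case $a_2=0$. For a general cubic, Aharony, Kol and Yankielowicz \cite{AKY} constructed the first orders of a perturbative solution and found an obstruction at third order. This obstruction was interpreted as a moment map in \cite{AGGPW}. The closest work to ours is by Ashmore, Petrini, Tasker and Waldram \cite{APTW}, who solve the holomorphic part of the equations and deduce the existence of a full solution from a continuity argument. That argument relies on a formal Kempf--Ness correspondence for an infinite-dimensional group. To our knowledge it has not been made rigorous, and no mathematical proof of existence was available even for the generic member of \eqref{eq:hesse}. Our proof does not use it.

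We now write the equations. Let $\Phi_-$ and $\Phi_+$ be complex pure spinors on a $6$-manifold, of odd and even degree, with almost generalized complex structures $\cJ_\pm$ \cite{Gua}. They are \emph{compatible} if $\cJ_\pm$ commute, $G=-\cJ_+\cJ_-$ is positive definite, and the densities $|\langle\Phi_\pm,\overline\Phi_\pm\rangle|$ given by the Mukai pairing agree. The $\pm1$-eigenbundles of $G$ are then the graphs of $B\pm g$, for a metric $g$ and a $2$-form $B$. The \emph{type IIB system}, for a compatible pair and a function $A$, is
\begin{equation}\label{eq:IIB}
\begin{split}
&d\Phi_-=0,\qquad d(e^{-A}\Re\Phi_+)=0,\\
&dF=0,\qquad\text{where } F=d^{\cJ_-}(e^{-3A}\Im\Phi_+).
\end{split}
\end{equation}
Here $d^{\cJ_-}$ is the generalized $d^c$ operator, and the second line is the Bianchi identity. By \cite{GMPT,Tom,KT}, a solution of \eqref{eq:IIB} determines a supersymmetric solution of type IIB supergravity with string frame metric $e^{2A}g_{3,1}+g$, where $g_{3,1}$ is the Minkowski metric. Up to normalization, the NS flux is $dB$, the Ramond--Ramond flux is $F$ twisted by the exponential of $B$, and the dilaton $\varphi$ is given by $|\langle\Phi_\pm,\overline\Phi_\pm\rangle|=e^{6A-2\varphi}\mathrm{vol}_g$. We use these results only to interpret our theorem, which is a statement about \eqref{eq:IIB}.

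Let $C=\RR_+\times Y$ be a cone with Euler vector field $E$. Following \cite{GGPSW}, a solution on $C$ is an \emph{$AdS_5$ solution} if there are functions $t$ and $u>0$, with $Et=1$ and $Eu=0$, such that
\begin{equation}\label{eq:AdS}
L_E\Phi_\pm=3\Phi_\pm,\quad e^{2A}=ue^{2t},\quad \iota_Eg=u\,dt,\quad \iota_EB=0,\quad \iota_EF=0 .
\end{equation}
The ten-dimensional metric is then the warped product $u(e^{2t}g_{3,1}+dt^2)+g_Y$ on $AdS_5\times Y$, and $B$, $F$ and $\varphi$ are pulled back from $Y$. The basic examples come from Sasaki--Einstein manifolds. In that case $C$ is Calabi--Yau, $\Phi_-$ is the holomorphic volume form $\Om$, and $F$ is a multiple of the volume form of $Y$.

For such a cone, let $V$ be the finite-dimensional space of holomorphic functions $f$ with $Ef=3f$. Let $K$ be the identity component of the compact group of isometries of $C$ which preserve the radius, the complex structure and $\Om$. We say that $f\in V$ is \emph{polystable} if its $K^\CC$-orbit is closed. The deformation with superpotential $f$ corresponds to the pure spinor $\Om+df$ (see \cite{MPZ,GS,APTW}).

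\begin{theorem}\label{th:intro}
Let $Y$ be a compact Sasaki--Einstein $5$-manifold with Calabi--Yau cone $(C,\Om)$. For every polystable $f$ in a neighbourhood of $0\in V$, the system \eqref{eq:IIB} has a smooth $AdS_5$ solution on $C$ with
$$
\Phi_-=\Om+df .
$$
If $f\neq0$, its Ramond--Ramond $3$-form flux is not zero. For $Y=S^5$ this applies to every small cubic \eqref{eq:hesse}, and the solutions depend real-analytically on $(a_1,a_2)$.
\end{theorem}

The Reeb foliation is allowed to be irregular, and the stabilizer of $f$ may have positive dimension. When $K$ is trivial there is no stability condition. This happens for the circle bundles over K\"ahler--Einstein del Pezzo surfaces of degree at most $5$. The theorem is local in $f$, and it does not treat the marginal directions given by the complex structure of $C$ or by the periods of $B$.

Our method comes from the work of Clarke, Garcia-Fernandez and Tipler \cite{CGT} on the Strominger system in dimension $7$. They regard Killing spinor equations coupled to a Bianchi identity as a system of mixed order, whose Douglis--Nirenberg symbol splits into separate elliptic blocks, and propose to study its solutions by Kuranishi's method. We bring \eqref{eq:IIB} to a form with the same property, and then compute the obstruction map and find its zeros. The last step is modelled on Sz\'ekelyhidi's treatment of constant scalar curvature K\"ahler metrics \cite{Sz}. The analogous deformation problem for generalized K\"ahler structures, where there is no Ramond--Ramond flux, was solved by Goto \cite{Goto}.

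The reduced system is introduced in Section \ref{sec:system} and solved in Sections \ref{sec:SE} and \ref{sec:proof}. In Section \ref{sec:gen} we use generalized geometry to pass from its solutions to solutions of \eqref{eq:IIB}.

\section{Deformations of Sasaki--Einstein backgrounds}\label{sec:system}

Let $Y$ be a compact connected Sasaki--Einstein $5$-manifold. Its cone $C$ has complex structure $I$, radius $e^{t_0}$ and Reeb field $\xi=IE$. We assume that $C$ carries a parallel $(3,0)$-form $\Om$, which is automatic when $Y$ is simply connected. We normalize it so that $\frac i8\Om\wedge\overline\Om$ is the Riemannian volume form. We set $d^c=i(\bar\partial-\partial)$, so that $d^ch=-dh\circ I$ on functions.

A form on $C$ is \emph{basic} if it is killed by the contractions and Lie derivatives along $E$ and $\xi$. Locally, basic forms are forms on a complex surface with the K\"ahler--Einstein form $\om=\frac12dd^ct_0$, whose Ricci form is $6\om$. We write $\nu_0=\frac12\om^2$, and we denote by $\Lambda$, $d^*$, $d^+$ and $\Delta=d^*d$ the usual transverse operators. Thus $\om\wedge a=(\Lambda a)\nu_0$ for $2$-forms, and $\Lambda dd^ch=-\Delta h$. For a basic $4$-form $a$ we put $\int a=\int_Yd^ct_0\wedge a$. Stokes' theorem, Hodge theory and Schauder theory hold for basic forms \cite{EK,BG}.

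Given $f\in V$, define a holomorphic bivector $\beta$ by
$$
\iota_{\beta(\zeta)}\Om=\zeta\wedge df,\qquad \zeta\in\Lambda^{1,0},\quad \beta(\zeta)\in T^{1,0}.
$$
It is invariant under $E$ and $\xi$. Let $\iota_\beta$ be the contraction with $\beta$, with the sign fixed by $[\iota_\beta,\zeta\wedge]=\iota_{\beta(\zeta)}$. For a real function $h$ we set
$$
X_h=2\Re\big(2i\beta(\partial h)\big),\qquad \iota_P=2i(\iota_\beta-\iota_{\bar\beta}),\qquad\text{so that}\quad[\iota_P,dh\wedge]=\iota_{X_h}.
$$
Since $\beta$ is skew, we have $X_h(k)=-X_k(h)$ and $dh(X_h)=d^ch(X_h)=0$.

Our first unknown is a function $t=t_0+\phi$, with $\phi$ basic. It determines
$$
X=X_t,\qquad \nu=\iota_\xi\iota_E\big(e^{-6t}\tfrac i8\Om\wedge\overline\Om\big)=e^{-6\phi}\nu_0 .
$$

\begin{lemma}\label{lem:div}
For $h$ basic and $v\in\fk$, the Lie algebra of $K$, we have
$$
L_X\nu=0,\qquad L_{X_h}\nu=6X(h)\nu,\qquad L_{Iv}\nu=6\,d^ct(v)\,\nu,\qquad 6\,\iota_X\nu=d\iota_P\nu .
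$$
\end{lemma}

\begin{proof}
If a vector field $Z$ commutes with $E,\xi$ and preserves $\Om\wedge\overline\Om$, then $L_Z\nu=-6Z(t)\nu$. This applies to $Iv$, because $L_{Iv}\Om=iL_v\Om=0$. It applies to $X_h$ and to $X$, because $L_{X_h}\Om=2i\bar\partial\partial h\wedge df$ has type $(2,1)$. The first three formulae follow. For any local basic function $h$ we have $\iota_{X_h}\nu=-dh\wedge\iota_P\nu$. Therefore $dh\wedge d\iota_P\nu=L_{X_h}\nu=6\,dh\wedge\iota_X\nu$, which gives the last formula.
\end{proof}

The second unknown is a real basic $2$-form $b$. We put
\begin{equation}\label{eq:defs}
\sigma=d^ct+\iota_Xb,\qquad w=\frac{(d\sigma)^2}{8\nu},\qquad \lambda=d^cw+\iota_{X_w}b+\tfrac12L_X^2\sigma .
\end{equation}
As $\sigma(X)=0$, the form $L_X\sigma=\iota_Xd\sigma$ is basic, and hence so is $\lambda$. The \emph{transverse system} for $(t,b)$ is
\begin{equation}\label{eq:transverse}
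\begin{split}
&db=0,\qquad b^{0,2}=\iota_\beta\big(\nu-\tfrac12b^2\big),\\
&d\lambda=0 .
\end{split}
\end{equation}
The second line will turn out to be the Bianchi identity, with $\lambda$ the $1$-form component of $F$. It is overdetermined, but it satisfies the following identity. The proof is given in Section \ref{sec:lift} and does not use Sections \ref{sec:SE} and \ref{sec:proof}.

\begin{lemma}\label{lem:identity}
If $(t,b)$ is smooth and satisfies the first line of \eqref{eq:transverse}, then
$$
(d\lambda)^{0,2}=-\iota_\beta(b\wedge d\lambda).
$$
\end{lemma}

\subsection{Main result}
From now on, $c$ denotes a positive constant depending only on $Y$, which may change from line to line.

\begin{theorem}\label{th:main}
Let $f\in V$ be polystable and sufficiently small. Then there is $f'\in K^\CC\cdot f$, with $|f'|\leq c|f|$, for which \eqref{eq:transverse} has a smooth solution $(t_0+\phi,b)$ satisfying
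$$
\|\phi\|_{C^4}\leq c|f'|^2,\qquad \|b\|_{C^4}\leq c|f'| .
$$
\end{theorem}

\subsection{Strategy of the proof}
Lemma \ref{lem:identity} allows us to replace $d\lambda=0$ by its trace. After writing $b=d\alpha$ and fixing a gauge, we get a determined system of order four in $\phi$ and order one in $\alpha$. With suitable weights its symbol is triangular, and at $f=0$ the two blocks are the ones studied in Section \ref{sec:SE}. We can therefore solve the system up to an obstruction $\mu(f)\in\fk^*$. We show that the leading term of $\mu$ is the moment map of $V$, and we control $\mu(f)$ on the stabilizer of $f$ by a Futaki type identity. A degree argument then gives a zero of $\mu$ on every small closed orbit.

\section{Sasaki--Einstein metrics revisited}\label{sec:SE}

When $f=0$, the first line of \eqref{eq:transverse} says that $b$ is a closed $(1,1)$-form, and the second says that $dd^cw=0$. Thus $w=e^{6\phi}(dd^ct)^2/8\nu_0$ is constant, which is the transverse K\"ahler--Einstein equation. At $\phi=0$ we have $w=1$, and
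\begin{equation}\label{eq:wdot}
\dot w=-\tfrac12(\Delta-12)\dot\phi .
\end{equation}
Let $\cH$ be the space of real basic functions with $\Delta h=12h$, and fix $0<\gamma<1$.

\begin{prop}\label{prop:SE}
\begin{enumerate}
\item Every closed basic $1$-form is exact. The operator $(d^*,d^+)$ is an isomorphism from basic $1$-forms of class $C^{5,\gamma}$ onto the pairs of class $C^{4,\gamma}$ made of a basic function orthogonal to $1$ and a basic self-dual form orthogonal to $\om$.
\item The map $v\mapsto h_v=d^ct_0(v)$ is an isomorphism $\fk\to\cH$. For every basic $1$-form $\zeta$,
\begin{equation}\label{eq:pair}
\int\zeta(v)\,\nu_0=-\frac12\int h_v\,(\Lambda d\zeta)\,\nu_0 .
\end{equation}
\end{enumerate}
\end{prop}

\begin{proof}
The transverse Ricci curvature is positive, so by Bochner's argument there are no basic harmonic $1$-forms or $(2,0)$-forms. Hence the self-dual harmonic forms are the multiples of $\om$, and (1) follows from Hodge theory.

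For $v\in\fk$, the equation $L_vd^ct_0=0$ reads $\iota_v\om=-\frac12dh_v$. This shows that $v\mapsto h_v$ is injective. It also gives $\zeta(v)\nu_0=-\frac12\zeta\wedge dh_v\wedge\om$, and \eqref{eq:pair} follows by Stokes' theorem. Since $L_{Iv}\om=-\frac12dd^ch_v$, we have $L_{Iv}\nu_0=\frac12(\Delta h_v)\nu_0$. Comparing with Lemma \ref{lem:div}, we find $h_v\in\cH$.

Conversely, let $h\in\cH$. By the transverse Lichnerowicz--Matsushima theorem \cite{FOW}, the contact vector field $v$ with Hamiltonian $h$ preserves the Sasakian structure. So $L_v\Om=ia\Om$ for a real constant $a$, and $L_{Iv}\nu_0=(6h-2a)\nu_0$. Integrating gives $a=0$, that is, $v\in\fk$.
\end{proof}

Write $X^f$ and $\kappa^f$ for the values of $X$ and $\iota_\beta\nu$ at $t=t_0$. They are $\RR$-linear in $f$, with $X^{if}=IX^f$ and $\kappa^{if}=i\kappa^f$. For $v\in\fk$ we have $[v,X^f]=X^{vf}$ and $L_v\kappa^f=\kappa^{vf}$, where $vf$ is the derivative of $f$ along $v$.

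\begin{lemma}\label{lem:herm}
The formula
$$
\langle f_1,f_2\rangle=4\int\kappa^{f_1}\wedge\overline{\kappa^{f_2}}+\int\big(\om(X^{f_1},IX^{f_2})-i\,\om(X^{f_1},X^{f_2})\big)\nu_0
$$
defines a $K$-invariant Hermitian inner product on $V$, linear in $f_1$. Moreover, $L_{X^f}\om\neq0$ whenever $f\neq0$.
\end{lemma}

\begin{proof}
Both terms are invariant semi-positive Hermitian forms. For basic $(1,0)$-covectors $\zeta,\zeta'$ we have $\iota_E(\zeta'\wedge\zeta\wedge df)=3f\,\zeta'\wedge\zeta$. So the $(0,2)$-form $\kappa^f$ vanishes only where $f$ does, and the first term is definite.

Suppose that $L_{X^f}\om=0$, so that $\iota_{X^f}\om=dh$ with $h$ basic. As $IX^f=X^{if}$ preserves $\nu_0$, we get $\int\om(X^f,IX^f)\nu_0=0$, and hence $\iota_{X^f}\nu_0=0$. By Lemma \ref{lem:div}, the self-dual form $\iota_P\nu_0=2i(\kappa^f-\overline{\kappa^f})$ is closed. It is therefore zero, and $f=0$.
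\end{proof}

We use this inner product on $V$, and we identify $\fk$ with $\fk^*$ by an invariant inner product. The moment map of $V$ is
$$
\mu_0(f)(v)=\Im\langle vf,f\rangle .
$$

\section{Proof of Theorem \ref{th:main}}\label{sec:proof}

\subsection{Linearisation and symbols}
For a basic function $\phi$ and a basic $1$-form $\alpha$, set $t=t_0+\phi$, $b=d\alpha$ and
$$
\mathbf E(f,\phi,\alpha)=\Big(\Lambda d\lambda,\ \ d^*\alpha,\ \ d^+\alpha-2\Re\iota_\beta\big(\nu-\tfrac12b^2\big)\Big).
$$
If the last component vanishes, then $(t,b)$ satisfies the first line of \eqref{eq:transverse}.

\begin{prop}\label{prop:kur}
There are a ball $U\subset V$ centred at $0$ and a real-analytic $K$-equivariant map $f\mapsto(\phi_f,\alpha_f)\in C^{4,\gamma}\times C^{5,\gamma}$ on $U$ such that
$$
\phi_f\perp\RR\oplus\cH,\qquad \mathbf E(f,\phi_f,\alpha_f)=(\theta_f,0,0),\qquad\theta_f\in\cH .
$$
The pair $(\phi_f,\alpha_f)$ is the only small one with these properties, and it is smooth. Furthermore, $\phi_f=O(|f|^2)$ and $\alpha_f=O(|f|)$.
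\end{prop}

\begin{proof}
By \eqref{eq:defs}, the first component of $\mathbf E$ has order at most four in $\phi$ and in $\alpha$. The other two have order one in $\alpha$ and order zero in $\phi$. Thus $\mathbf E$ is a real-analytic map
$$
V\times C^{4,\gamma}\times C^{5,\gamma}\longrightarrow C^{0,\gamma}\times C^{4,\gamma}\times C^{4,\gamma}.
$$
Its first two components are orthogonal to $1$, and the third is orthogonal to $\om$. By \eqref{eq:wdot}, its derivative at the origin is
$$
(\dot f,\dot\phi,\dot\alpha)\longmapsto\Big(\tfrac12\Delta(\Delta-12)\dot\phi,\ \ d^*\dot\alpha,\ \ d^+\dot\alpha-2\Re\kappa^{\dot f}\Big).
$$
The operator $\Delta(\Delta-12)$ is invertible on the orthogonal complement of $\RR\oplus\cH$. We restrict $\phi$ to this complement and project the first component of $\mathbf E$ onto it. By Proposition \ref{prop:SE}(1), the implicit function theorem applies. It gives the map, its uniqueness and the stated orders of vanishing. Equivariance follows from uniqueness.

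For smoothness, work in a transverse chart. Give $(\phi,\alpha)$ the Douglis--Nirenberg weights $(4,5)$, and give the three equations the weights $(0,-4,-4)$. Then $\alpha$ does not appear in the principal part of the first equation, so the symbol is triangular. At $f=0$ its diagonal blocks are the symbols of $\frac12\Delta^2$ and $(d^*,d^+)$. Hence the system is elliptic at $(\phi_f,\alpha_f)$ for small $f$. As $\theta_f$ is smooth, the interior regularity theorem for nonlinear elliptic systems of mixed order \cite{DN} shows that $(\phi_f,\alpha_f)$ is smooth.
\end{proof}

\subsection{The obstruction map}
In what follows, $t,b,\sigma,w,\lambda$ are evaluated at $(f,\phi_f,\alpha_f)$. Define a continuous equivariant map $\mu\colon U\to\fk^*$ by
\begin{equation}\label{eq:mu}
\mu(f)(v)=\int\lambda(v)\,\nu_0=-\frac12\int h_v\,\theta_f\,\nu_0 ,
\end{equation}
where the second equality is \eqref{eq:pair}. By Proposition \ref{prop:SE}(2), $|\mu(f)|$ is comparable to $\|\theta_f\|_{L^2}$.

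\begin{prop}\label{prop:mu}
After shrinking $U$, the following hold for all $f\in U$.
\begin{enumerate}
\item $\|d\lambda\|_{L^2}\leq c|\mu(f)|$. In particular, $(t,b)$ solves \eqref{eq:transverse} if and only if $\mu(f)=0$.
\item $|\mu(f)-\mu_0(f)|\leq c|f|^3$.
\item If $v\in\fk$ and $vf=0$, then $|\mu(f)(v)|\leq c|f|^2\,|v|\,|\mu(f)|$.
\end{enumerate}
\end{prop}

\begin{proof}
(1) The self-dual part of $d\lambda$ is $\frac12\theta_f\om+2\Re(d\lambda)^{0,2}$, and Lemma \ref{lem:identity} gives $|(d\lambda)^{0,2}|\leq c|f|^2|d\lambda|$. Since $\int d\lambda\wedge d\lambda=0$,
$$
\|d\lambda\|^2_{L^2}=2\|d^+\lambda\|^2_{L^2}\leq\|\theta_f\|^2_{L^2}+c|f|^4\|d\lambda\|_{L^2}^2 .
$$
The last term can be absorbed when $f$ is small.

(2) We have $X=X^f+O(|f|^3)$, $b=O(|f|)$ and $b^{0,2}=\kappa^f+O(|f|^2)$. Modulo $O(|f|^3)$, formula \eqref{eq:defs} becomes
$$
w\equiv1-\tfrac12(\Delta-12)\phi_f+\tfrac12\Lambda d\iota_{X^f}b,\qquad \lambda\equiv d^cw+L_{X^f}\iota_{X^f}\om .
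$$
We use \eqref{eq:pair} twice, together with $\Delta h_v=12h_v$, to get
$$
\int d^cw(v)\,\nu_0=6\int h_vw\,\nu_0\equiv3\int h_v(\Lambda d\iota_{X^f}b)\,\nu_0=-6\int b(X^f,v)\,\nu_0 .
$$
By Lemma \ref{lem:div} and Stokes' theorem, the last expression equals
$$
6\int\iota_vb\wedge\iota_{X^f}\nu_0=\int L_vb\wedge2i\big(\kappa^f-\overline{\kappa^f}\big)\equiv4\Im\int\kappa^{vf}\wedge\overline{\kappa^f}.
$$
On the other hand, $X^f$ preserves $\nu_0$, and so
$$
\int(L_{X^f}\iota_{X^f}\om)(v)\,\nu_0=\int\om(X^f,[v,X^f])\,\nu_0=\int\om(X^f,X^{vf})\,\nu_0 .
$$
The sum of the two contributions is $\Im\langle vf,f\rangle$.

(3) By equivariance, $v$ preserves $t$ and $b$, and hence also $X$, $\sigma$ and $\nu$. We claim that
\begin{equation}\label{eq:futaki}
\int\lambda(v)\,\nu=0 .
\end{equation}
Write $\iota_vb=dm$ with $m$ basic. Lemma \ref{lem:div} gives
\begin{align*}
\int d^cw(v)\,\nu&=\int w\,L_{Iv}\nu=6\int w\,d^ct(v)\,\nu,\\
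\int b(X_w,v)\,\nu&=\int X_m(w)\,\nu=-6\int w\,X(m)\,\nu=6\int w\,b(X,v)\,\nu,\\
\int(L_X^2\sigma)(v)\,\nu&=\int X\big(X(\sigma(v))\big)\,\nu=0 .
\end{align*}
Therefore $\int\lambda(v)\nu=6\int\sigma(v)w\,\nu=\frac34\int\sigma(v)(d\sigma)^2$.

As in \cite{FOW}, the last integral is unchanged when a $v$-invariant basic $1$-form $a$ is added to $\sigma$. Indeed, $\iota_vd\sigma=-d(\sigma(v))$, so its variation is
$$
\int a(v)(d\sigma)^2+2\int\sigma(v)\,da\wedge d\sigma=2\int d\big(\sigma(v)\,a\wedge d\sigma\big)=0 .
$$
We may thus replace $\sigma$ by $d^ct_0$. The integral becomes a multiple of $\int h_v\nu_0=0$, and \eqref{eq:futaki} follows.

Now write $\lambda=dk+\lambda'$ with $d^*\lambda'=0$. By (1) and Proposition \ref{prop:SE}(1), $\|\lambda'\|_{L^2}\leq c|\mu(f)|$. Since $v$ preserves both $\nu_0$ and $\nu$, equation \eqref{eq:futaki} gives
$$
\mu(f)(v)=\int\lambda'(v)\,(\nu_0-\nu).
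$$
We conclude using $\nu_0-\nu=O(|f|^2)$.
\end{proof}

\subsection{Zeros of the obstruction map}
We use the following facts from \cite{KN,MFK}. A $K^\CC$-orbit in $V$ is closed if and only if it meets $\mu_0^{-1}(0)$. In that case the intersection is the set of vectors of least norm in the orbit. Two closed orbits on which all invariant polynomials agree are equal.

\begin{lemma}\label{lem:gap}
There is $\delta>0$ such that $|\mu_0(f)|\geq\delta|f|^2$ whenever the orbit of $f$ contains a vector $\tilde f$ with $|\tilde f|^2\leq\frac12|f|^2$.
\end{lemma}

\begin{proof}
Suppose not. By scaling and compactness we find $f$ and $\tilde f$ on which all invariant polynomials agree, with $|f|=1$, $\mu_0(f)=0$ and $|\tilde f|^2\leq\frac12$. Let $\hat f$ be a vector of least norm in the closure of the orbit of $\tilde f$. Then $\mu_0(\hat f)=0$, so $\hat f$ and $f$ lie on the same closed orbit. Both have least norm there, which contradicts $|\hat f|\leq|\tilde f|<1$.
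\end{proof}

For $v\in\fk$, let $e^{iv}f$ denote the pull-back of $f$ by the time-one flow of $Iv$. This flow exists because $Iv$ commutes with $E$, and it preserves $I$, $\Om$ and $E$.

\begin{prop}\label{prop:zero}
If $\mu_0(f)=0$ and $f$ is small enough, there is $v\in\fk$ such that $|e^{iv}f|^2\leq2|f|^2$ and $\mu(e^{iv}f)=0$.
\end{prop}

\begin{proof}
We may assume that $f\neq0$. Let $S\subset K$ be the stabilizer of $f$, with Lie algebra $\fs$, and let $\fm$ be the space of $S$-fixed vectors in $\fs^\perp$. For $v\in\fm$, the vector $f_v=e^{iv}f$ is fixed by $S$. By equivariance, $\mu(f_v)\in\fm\oplus\fs$ and $\mu_0(f_v)\in\fm$. Let $\pi$ be the orthogonal projection onto $\fm$, and set
$$
D=\{v\in\fm:|f_v|^2\leq2|f|^2\}.
$$

We claim that $\pi\mu(f_v)=0$ for some $v\in D$. This is clear if $\fm=0$. Otherwise, let $0\neq v\in\fm$. The function $\tau\mapsto|f_{\tau v}|^2$ is strictly convex because $vf\neq0$, and its derivative $-2\mu_0(f_{\tau v})(v)$ vanishes at $\tau=0$. Hence $D$ is a compact star-shaped ball, and $\mu_0(f_v)(v)<0$ on $\partial D$. The map $v\mapsto\mu_0(f_v)$ therefore has non-zero degree on $D$. On $\partial D$, Proposition \ref{prop:mu}(2) and Lemma \ref{lem:gap} give
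$$
|\pi\mu(f_v)-\mu_0(f_v)|\leq c|f_v|^3<\delta|f_v|^2\leq|\mu_0(f_v)|,
$$
provided that $f$ is smaller than a constant depending only on $Y$. So $v\mapsto\pi\mu(f_v)$ has the same degree, and the claim follows.

For such a $v$, the vector $\mu(f_v)$ lies in $\fs$ and hence annihilates $f_v$. Proposition \ref{prop:mu}(3) gives $|\mu(f_v)|^2\leq c|f_v|^2|\mu(f_v)|^2$. Thus $\mu(f_v)=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:main}]
Replace $f$ by a vector of least norm in its orbit, and let $f'=e^{iv}f$ be given by Proposition \ref{prop:zero}. By Proposition \ref{prop:mu}(1), $(t_0+\phi_{f'},d\alpha_{f'})$ solves \eqref{eq:transverse}. The estimates are those of Proposition \ref{prop:kur}.
\end{proof}

\begin{remark}
Some stability condition is needed. If $f\neq0$ is small and $0$ lies in the closure of its orbit, then $\mu(f)\neq0$ by Lemma \ref{lem:gap} and Proposition \ref{prop:mu}(2). So the transverse system has no small solution for $f$ in the gauge of Proposition \ref{prop:kur}. We make no claim about strictly semistable $f$.
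\end{remark}

\section{Pure spinors and generalized geometry in dimension $6$}\label{sec:gen}

We now pass from \eqref{eq:transverse} to \eqref{eq:IIB}. The generalized vectors $E$, $\xi$, $dt$ and $\cJ_-dt$, and the contact form $\sigma$, already appear in the analysis of $AdS_5$ solutions in \cite{GGPSW,GS}.

\subsection{The generalized complex cone}
Sections $Z+\zeta$ of $T\oplus T^*$ act on forms by $\iota_Z+\zeta\wedge$, and all commutators below are graded. We adopt the convention that the structure defined by a pure spinor acts as $-i$ on its annihilator.

The annihilator of $\Phi_-=\Om+df$ is spanned by $T^{0,1}$ and the elements $\zeta-\beta(\zeta)$, for $\zeta\in\Lambda^{1,0}$. Therefore $\Phi_-$ is pure, and $\cJ=\cJ_-$ is given by
$$
\cJ Z=IZ,\qquad\cJ dh=d^ch+X_h .
$$
The action of $\cJ$ on forms is the operator $\bJ=i(q-p)+\iota_P$, where $(p,q)$ is the bidegree. It satisfies $[\bJ,e]=\cJ e$ for every section $e$ of $T\oplus T^*$. Since $d\Phi_-=0$, the structure $\cJ$ is integrable. Hence $d^\cJ=[\bJ,d]$ satisfies \cite{Gua}
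$$
(d^\cJ)^2=0,\qquad[d,d^\cJ]=0,\qquad[\bJ,d^\cJ]=-d,\qquad[d^\cJ,h]=\cJ dh .
$$
Let $U^0=\ker\bJ$. This space is preserved by $dd^\cJ$, and its closed elements are $d^\cJ$-closed. For a real even basic form $a=a_0+a_2+a_4$,
\begin{equation}\label{eq:U0}
a\in U^0\iff a_2^{0,2}=-\iota_\beta a_4 .
\end{equation}
Indeed, this is the vanishing of the degree two part of $\bJ a$. It implies the vanishing of the degree zero part $\iota_Pa_2$, because $\iota_\beta$ and $\iota_{\bar\beta}$ commute.

For $h$ basic or $h=t$, the operator
$$
\Theta_h=[d,\cJ dh]=dd^ch\wedge{}+L_{X_h}
$$
preserves basic forms and commutes with $d$. Put
$$
\eta=\cJ dt=d^ct+X,\qquad \Theta=\Theta_t,\qquad N=dt\cdot\eta .
$$
The sections $dt$ and $\eta$ are null and orthogonal, so $N^2=0$ and $[\bJ,N]=0$. The identities above give
\begin{equation}\label{eq:comm}
[d^\cJ,dt]=-\Theta,\qquad[d^\cJ,\eta]=0,\qquad[\bJ,\Theta]=0,\qquad[\Theta,\eta]=0 .
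\end{equation}
Finally, on even basic forms we have the symmetric pairing
$$
Q(a,a')=a_0a'_4-a_2\wedge a_2'+a_4a_0',
$$
and it satisfies
\begin{equation}\label{eq:Q}
Q(\Theta_ha,a')+Q(a,\Theta_ha')=L_{X_h}Q(a,a').
\end{equation}

\subsection{From the transverse system to the type IIB system}\label{sec:lift}
Suppose that $(t,b)$ is smooth and satisfies the first line of \eqref{eq:transverse}. Define
$$
s=1+b+\tfrac12b^2-\nu,\qquad s'=\tfrac12\Theta s .
$$
By \eqref{eq:U0} and \eqref{eq:comm}, these are closed basic forms in $U^0$. We have $s'_0=0$ and $s_2'=\frac12d\sigma$. Using \eqref{eq:Q} and $L_X\nu=0$, we obtain
\begin{equation}\label{eq:norms}
Q(s,s)=-2\nu,\qquad Q(s,s')=0,\qquad Q(s',s')=-2w\nu .
\end{equation}

\begin{lemma}\label{lem:F}
The form $F=d^\cJ(ws-Ns')$ is given by
\begin{equation}\label{eq:F}
F=(\cJ dw)\cdot s+\eta\cdot\Theta s' .
\end{equation}
Its $1$-form component is $\lambda$, and $dF=d\lambda+b\wedge d\lambda$.
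\end{lemma}

\begin{proof}
Formula \eqref{eq:F} follows from \eqref{eq:comm} and $d^\cJ s=d^\cJ s'=0$. Its part of degree one is $d^cw+\iota_{X_w}b+\frac12\iota_XL_Xd\sigma=\lambda$. Differentiating \eqref{eq:F}, we see that
$$
\cE:=dF=\Theta_ws+\Theta^2s'
$$
is basic, with $\cE_0=0$ and $\cE_2=d\lambda$. By \eqref{eq:Q}, \eqref{eq:norms} and Lemma \ref{lem:div},
\begin{align*}
Q(s,\Theta_ws)&=-L_{X_w}\nu=-6X(w)\nu,\\
Q(s,\Theta s')&=-2Q(s',s')=4w\nu,\\
Q(s,\Theta^2s')&=L_X(4w\nu)-2Q(s',\Theta s')=4X(w)\nu+2X(w)\nu .
\end{align*}
Hence $Q(s,\cE)=0$, that is, $\cE_4=b\wedge\cE_2$.
\end{proof}

\begin{proof}[Proof of Lemma \ref{lem:identity}]
The basic form $dF=dd^\cJ(ws-Ns')$ lies in $U^0$. Apply \eqref{eq:U0} and Lemma \ref{lem:F}.
\end{proof}

\begin{theorem}\label{th:lift}
Let $(t_0+\phi,b)$ be a smooth solution of \eqref{eq:transverse}, with $|f|+\|\phi\|_{C^2}+\|b\|_{C^1}$ small. Set $u=w^{-1/2}$ and $e^{2A}=ue^{2t}$. Then
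$$
\Phi_-=\Om+df,\qquad\Phi_+=e^{3A}w\,(1-iuN)(us'+is)
$$
is an $AdS_5$ solution of \eqref{eq:IIB}, with flux $F$ given by \eqref{eq:F}.
\end{theorem}

\begin{proof}
We first check compatibility. Let $\Xi=us'+is$. By \eqref{eq:norms}, $Q(\Xi,\Xi)=0$ and $Q(\Xi,\overline\Xi)=-4\nu$. As $\Xi_0=i$, the first equality says that $\Xi=i\exp(-i\Xi_2)$, so $\Xi$ is pure. The operator $1-iuN=\exp(-iuN)$ belongs to the complex spin group, and thus $\Phi_+$ is pure. Its Mukai pairing is
$$
\langle\Phi_+,\overline\Phi_+\rangle=2iu\,w^2e^{6A}\,dt\wedge d^ct\wedge Q(\Xi,\overline\Xi)=-8i\,e^{6t}dt\wedge d^ct\wedge\nu=\Om\wedge\overline\Om .
$$
This agrees up to sign with $\langle\Phi_-,\overline\Phi_-\rangle$. Since $\bJ\Phi_+=0$, the structure $\cJ$ preserves the annihilator of $\Phi_+$, and so it commutes with $\cJ_+$.

When $f$, $\phi$ and $b$ vanish, $\Phi_+$ is a multiple of $\exp(-i(dt_0\wedge d^ct_0+\om))$, and $G$ is the generalized metric of the cylinder $\RR\times Y$. In general $G$ is invariant under $E$. As $Y$ is compact, $G$ stays positive definite for small data.

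Next we check the equations. We have
$$
e^{-A}\Re\Phi_+=e^{2t}(s'+Ns),\qquad e^{-3A}\Im\Phi_+=ws-Ns' .
$$
The differential of the first form is $e^{2t}dt\wedge(2s'-\Theta s)=0$. The Bianchi identity follows from Lemma \ref{lem:F} and $d\lambda=0$.

It remains to verify \eqref{eq:AdS}. The homogeneity of $\Phi_\pm$ is clear, and \eqref{eq:F} gives $\iota_EF=0$. From $\iota_\xi N\Xi=-dt\wedge\Xi$ we see that $\xi-iu\,dt$ annihilates $\Phi_+$. Hence $\cJ_+\xi=-u\,dt$, and so $GE=u\,dt$. Thus $E\pm u\,dt$ lies in the $\pm1$-eigenbundle of $G$. This means that $\iota_Eg=u\,dt$ and $\iota_EB=0$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{th:intro}]
Theorems \ref{th:main} and \ref{th:lift} give an $AdS_5$ solution with $\Phi_-=\Om+df'$, for some $f'$ in the orbit of $f$. The two functions are related by a composition of elements of $K$ and flows of vector fields $Iv$. These maps preserve $\Om$ and $E$, so pulling back gives a solution with $\Phi_-=\Om+df$.

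The Ramond--Ramond $3$-form is $F_3\pm B\wedge F_1$, where $B=O(|f'|)$ and $F_1=\lambda=O(|f'|^2)$. By \eqref{eq:F},
$$
\iota_\xi F_3=\tfrac12L_Xd\sigma=L_{X^{f'}}\om+O(|f'|^2).
$$
The leading term is an injective linear function of $f'$, by Lemma \ref{lem:herm}. So the $3$-form flux is not zero when $f\neq0$ is small.

Finally, let $Y=S^5$, so that $K=SU(3)$. The cubics \eqref{eq:hesse} are fixed by the subgroup generated by the cyclic permutation of the coordinates and $\mathrm{diag}(1,e^{2\pi i/3},e^{4\pi i/3})$. This subgroup acts irreducibly on $\CC^3$, so it fixes no non-zero element of $\fk$. By equivariance, $\mu_0$ and $\mu$ vanish on all these cubics. They are therefore polystable, and we can take $f'=f$. The solutions depend real-analytically on $(a_1,a_2)$ by Proposition \ref{prop:kur}.
\end{proof}

\end{document}
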